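# When can a linear classifier be learned from misclassified labels?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Errors in recorded class labels are commonly modelled by a misclassification matrix. Existing methods with guarantees invert this matrix, although invertibility is not needed for statistical consistency. Whether an efficient algorithm can do without it has been open even for three classes with linear boundaries, where the only lower bound is for statistical query algorithms. We settle this question under the standard learning with errors assumption, which follows from the worst-case quantum hardness of lattice problems. For a misclassification matrix with distinct rows, three-class linear classifiers can be learned in polynomial time under every covariate distribution if and only if the matrix is nonsingular. The same dichotomy holds for multinomial logistic regression with any fixed number of classes. Our algorithm for the nonsingular case needs neither the matrix nor a bound on the regression coefficients. Our lower bound applies to all algorithms and all forms of prediction rule, even when the matrix is known, and becomes $2^{d^{\Omega(1)}}$ in dimension $d$ under a subexponential form of the assumption. The same reduction shows that a mixture of just two linear classifiers is hard to learn.

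## 1. Introduction

*Label misclassification* occurs whenever the recorded class of an observation comes from a fallible rater, test or questionnaire. In the standard model, an observation of true class $i$ is recorded as class $j$ with probability $m_{ij}$, whatever its covariates. Statisticians study this as regression with a misclassified outcome (Magder and Hughes, 1997; Song et al., 2020). In learning theory it is called *random classification noise* (Angluin and Laird, 1988).

The usual remedy is to invert the matrix $\mathbf M=(m_{ij})$. True and recorded class proportions satisfy $\mathbf q=\mathbf M'\mathbf p$, which can be solved for $\mathbf p$ (Lipton et al., 2018; Datta et al., 2018). The same inversion gives unbiased loss functions for training classifiers (Natarajan et al., 2013; Patrini et al., 2017). With two classes nothing is lost, since a singular matrix makes the labels useless, and Blum et al. (1998) showed how to learn a noisy halfspace in polynomial time under any covariate distribution.

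With three or more classes, a singular matrix can leave the labels highly informative. Diakonikolas et al. (2025) observed that the available methods all depend on its smallest singular value, and that the computational complexity of the problem was open even for three classes. They proved a super-polynomial lower bound for *statistical query* algorithms, which see the data only through approximate expectations (Kearns, 1998). Such bounds do not cover all efficient algorithms. For closely related distributions, lattice basis reduction is known to overcome them (Zadik et al., 2022).

We answer the question for unrestricted algorithms, assuming hardness of the *learning with errors* (LWE) problem of Regev (2009). For every singular matrix with distinct rows, no polynomial-time algorithm learns three-class linear classifiers. None learns multinomial logistic regression either, for any fixed number of classes. Conversely, we give a polynomial-time algorithm for both models and every nonsingular matrix. The main new tool is a random rescaling of LWE ciphertexts. It erases the encrypted message almost completely, except on a thin slab of covariate space that only the key holder can locate.

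We also treat labels produced by one of two linear classifiers, chosen at random, and show that this model is hard to learn. Known cryptographic lower bounds for noiseless intersections of halfspaces require the number of halfspaces to grow with the dimension (Klivans and Sherstov, 2009; Daniely and Vardi, 2021; Tiegel, 2024).

Section 1.1 gives an example. Sections 2 and 3 treat nonsingular and singular matrices, Section 4 treats mixtures, and Section 5 discusses what remains open. All proofs are in Appendix A.

### 1.1. Motivating example

Consider two specific diagnoses and a residual category, recorded according to

$$
\mathbf M=\begin{pmatrix}0.6&0&0.4\\0&0.6&0.4\\0.3&0.3&0.4\end{pmatrix}.
$$

In each class the correct label is the most likely one. Minimizing the number of training errors therefore recovers a linear classifier from polynomially many observations, given unlimited computing time.

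However, the third row is the average of the first two. A subpopulation from class 3 has the same label frequencies as an equal mixture of classes 1 and 2. An analyst can tell them apart only by finding a covariate pattern that splits the mixture. We will show that finding one can be as hard as breaking lattice-based encryption.

## 2. Learning with a nonsingular matrix

### 2.1. Model and naive approach

The number of classes $C\ge2$ is fixed throughout. The covariate vector $\mathbf x$ has an arbitrary distribution on $\{1\}\times\{0,1\}^{d-1}$, the first coordinate being an intercept. Real covariates recorded to finite precision are covered by using their binary digits. Let $\mathbf p(\mathbf x)$ be the conditional distribution of the true class $G$. We consider two models, with unrestricted coefficients $\boldsymbol\beta_i\in\mathbb R^d$:

- the *logistic model*, in which $p_i(\mathbf x)\propto\exp(\boldsymbol\beta_i'\mathbf x)$;
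- the *linear classifier model*, in which $G=\arg\max_i\boldsymbol\beta_i'\mathbf x$, with ties going to the smallest index.

We observe independent copies of $(\mathbf x,Y)$, where $P(Y=j\mid G=i,\mathbf x)=m_{ij}$. Writing $\mathbf y$ for the indicator vector of $Y$,

$$
\mathbf q(\mathbf x)=E(\mathbf y\mid\mathbf x)=\mathbf M'\mathbf p(\mathbf x).\tag{1}
$$

We denote the $i$th row of $\mathbf M$ by $\mathbf M_{i*}$ and its smallest singular value by $\sigma(\mathbf M)$.

A *learner* is a possibly randomized algorithm that outputs a rule $\mathbf h$ of any form, with values in $[0,1]^C$. Its running time includes reading the sample and evaluating $\mathbf h$ at a new point. It has *accuracy* $\epsilon$ if, for every covariate distribution and all coefficients,

$$
E\|\mathbf h(\mathbf x)-\mathbf q(\mathbf x)\|^2\le\epsilon,
$$

where the expectation covers the training run and an independent $\mathbf x$.

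For linear classifiers with $\Delta=\min_{i\ne j}(m_{ii}-m_{ij})>0$, this is equivalent to the usual goal of near-optimal classification error. A rule of accuracy $\epsilon$ gives the classifier $\arg\max_jh_j$, whose excess error is at most $2\epsilon/\Delta^2$. A classifier $\widehat G$ with excess error $\epsilon$ gives the rule $\mathbf M_{\widehat G*}$, which has accuracy $2\epsilon/\Delta$.

The naive approach substitutes the unbiased vector $(\mathbf M')^{-1}\mathbf y$ for the true label in the logistic loss. This requires $\mathbf M$ to be known. Its guarantees also deteriorate with the size of the coefficients, because an unbounded loss now carries weights of both signs. For linear classifiers and known $\mathbf M$ one can use statistical query versions of the perceptron instead (Blum et al., 1998). The next algorithm covers both models and does not use $\mathbf M$.

### 2.2. Calibration within trimmed strata

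We stratify the sample by the current prediction, discard high-leverage points in each stratum, and look for a linear trend in the residuals. The trimming follows Blum et al. (1998) and Dunagan and Vempala (2004). The updating scheme is that of multicalibration (Hébert-Johnson et al., 2018), and Kalai (2004) used related stratification to learn monotone functions of a linear predictor.

Given an integer $K$, set

$$
\rho=K^{-6},\qquad L=(K^6+1)^C,\qquad \alpha=\frac{\rho}{KL},\qquad N=\alpha^{-5}.
$$

Draw observations $(\mathbf x_t,\mathbf y_t)$, $t=1,\ldots,N$. Start with $\mathbf h=\mathbf 0$ and repeat the following steps at most $\alpha^{-2}+1$ times.

1. *Stratify.* Partition the covariate space by the value of $(\lfloor h_j(\mathbf x)/\rho\rfloor)_{j\le C}$. There are at most $L$ strata.

2. *Trim.* For a stratum $S$ with $N_S\ge1$ sample points, let $R$ be the set of their indices and put $\mathbf A=\sum_{t\in R}\mathbf x_t\mathbf x_t'$. Write $\mathbf A^+$ for its Moore–Penrose inverse. While some $t\in R$ has $\mathbf x_t'\mathbf A^+\mathbf x_t>K/N_S$, delete that index and recompute $\mathbf A$. With the final $\mathbf A$, define
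$$
S^*=\{\mathbf x\in S\cap\operatorname{col}(\mathbf A):\mathbf x'\mathbf A^+\mathbf x\le K/N_S\}.
$$

3. *Test.* Each retained index $t\in R$ defines the function
$$
\phi_t(\mathbf x)=(N_S/K)\,\mathbf x_t'\mathbf A^+\mathbf x\;I(\mathbf x\in S^*),
$$
which lies in $[-1,1]$ by the Cauchy–Schwarz inequality. Over all strata, search for such a function $\phi$ and a class $j$ for which the sample mean of $(y_j-h_j)\phi$ exceeds $2\alpha$ in absolute value. If there is none, stop.

4. *Update.* Replace $h_j$ by $h_j\pm\alpha\phi$, using the sign of that mean, and truncate to $[0,1]$.

**Theorem 1.** *There is a constant $\kappa$, depending only on $C$, such that the following holds. Let $\epsilon,\sigma_0\in(0,1]$ and $K=\lceil\kappa\{d/(\epsilon\sigma_0)\}^4\rceil$. For every $\mathbf M$ with $\sigma(\mathbf M)\ge\sigma_0$, the algorithm has accuracy $\epsilon$ in both the logistic and the linear classifier model. Its running time is polynomial in $d$, $1/\epsilon$ and $1/\sigma_0$.*

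Theorem 1 is unconditional. Nonsingularity enters only once in its proof: by (1), if the recorded labels have no linear trend in a stratum, then neither do the true classes. If $\mathbf M$ is known, $(\mathbf M')^{-1}\mathbf h$ estimates $\mathbf p(\mathbf x)$ with mean squared error at most $\epsilon/\sigma_0^2$.

## 3. Learning with a singular matrix

### 3.1. The hardness assumption

Let $\chi_n$ be the distribution of a $N(0,4n)$ variable, rounded to the nearest integer and conditioned to lie in $[-n,n]$. Let $Q\ge n^2$ be prime. In the LWE problem we receive independent pairs $(\mathbf a,b)\in\mathbb Z_Q^n\times\mathbb Z_Q$, with $\mathbf a$ uniform, and must test between two hypotheses:

- $H_0$: $b$ is uniform and independent of $\mathbf a$.
- $H_1$: $b=\mathbf s'\mathbf a+e\bmod Q$, where the secret $\mathbf s\sim\chi_n^{\otimes n}$ is drawn once and $e\sim\chi_n$ is drawn afresh for each pair.

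The *advantage* of a test is the difference between its probabilities of declaring $H_1$ under the two hypotheses.

**Assumption.** *(Standard form.) For every polynomially bounded $Q=Q(n)$, every polynomial-time test has advantage $n^{-\omega(1)}$.*

*(Subexponential form.) For some $a\in(0,1/2)$, the same holds whenever both $Q$ and the running time are at most $2^{n^a}$.*

Regev (2009) showed that an efficient test for LWE with a uniform secret and polynomial prime modulus gives an efficient quantum algorithm for approximating the length of the shortest vector of any lattice within a polynomial factor. Applebaum et al. (2009) showed that drawing the secret from the error distribution makes the problem no easier. Our conditioning changes that distribution by only $2^{-\Omega(n)}$ in total variation.

### 3.2. Hiding a label by random rescaling

Fix label distributions $\mathbf g_1,\ldots,\mathbf g_r$ that are not all equal, and positive weights $\pi_i$ summing to one. Put $\mathbf g_0=\sum_i\pi_i\mathbf g_i$. In the lower bounds, all fixed probabilities are taken to be rational, and implied constants may depend on them.

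Let $\eta=Q^{-1/2}$, and write $\langle z\rangle$ for the representative of $z$ modulo 1 in $[-1/2,1/2)$. We convert each pair $(\mathbf a,b)$ into a labelled observation.

1. Draw $Z\in\{1,\ldots,r\}$ with probabilities $\pi_i$, and then draw $Y\sim\mathbf g_Z$.

2. Independently draw $U$, $c$ and $\zeta_0,\ldots,\zeta_n$ uniformly on $[-1/8,1/8]$, $[1,2]$ and $[0,1)$ respectively. Put $\omega=Z+U$ and
$$
v_0=\Big\langle\frac{b+\zeta_0}{Q}+\frac{\eta\omega}{c}\Big\rangle,\qquad v_k=\Big\langle\frac{a_k+\zeta_k}{Q}\Big\rangle\ \ (1\le k\le n),\qquad \mathbf w=c\,\mathbf v.\tag{2}
$$

3. Round each coordinate of $\mathbf w$ down to a multiple of $2^{-\lfloor n/2\rfloor}$, giving $\widehat{\mathbf w}$. Let $\mathbf x$ list an intercept and the binary digits of all the numbers $1+\widehat w_k$ and $1+\widehat w_k\widehat w_l$. Output $(\mathbf x,Y)$.

There are about $n^2/2$ such numbers, each with at most $n+2$ digits. For large $n$ we can therefore pad $\mathbf x$ with zeros to dimension $d=n^3$. Every quadratic polynomial in

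$$
\tau=\Big(\widehat w_0-\sum_{k=1}^ns_k\widehat w_k\Big)\Big/\eta
$$

is then a linear function of $\mathbf x$.

The vector $\mathbf v$ is an encryption of $\omega$, and the unreported multiplier $c$ is the essential addition. Under $H_1$ we have $\tau\approx\omega+cJ/\eta$, where the integer $J$ counts wrap-arounds modulo 1. If $J=0$, then $\tau$ reveals $Z$. If $J\ne0$, a tiny change in $c$ compensates for any change in $\omega$, so even the key holder learns almost nothing about $Z$.

To state this precisely, define the disjoint events

$$
B_i=\{|\tau-i|\le1/4\}\quad(1\le i\le r),\qquad B_0=\{|\tau|\ge r+2\}.
$$

**Lemma 1.** *Let $n$ be large and $n^{10}\le Q\le2^{\sqrt n}$. Under $H_0$, $Y$ has distribution $\mathbf g_0$ and is independent of $\mathbf x$. Under $H_1$, given any secret $\mathbf s\ne\mathbf 0$, the law of $(\mathbf x,Y)$ is within total variation distance $O(n^2Q^{-1/2})$ of a law $P_{\mathbf s}$ under which:*

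*(a) one of $B_0,\ldots,B_r$ always occurs;*

*(b) on $B_i$, the conditional distribution of $Y$ given $\mathbf x$ is exactly $\mathbf g_i$, for $0\le i\le r$;*

*(c) $P_{\mathbf s}(B_i)\ge\pi_i/(2n^2)$ for $1\le i\le r$.*

Treating ciphertexts as covariates, with quadratic features, follows Klivans and Sherstov (2009). Parallel hyperplanes with randomized spacing appear in the lower bounds for Massart noise of Diakonikolas and Kane (2022) and Diakonikolas et al. (2022), where the noise rates need only satisfy an inequality. The idea of making one class imitate a mixture of the others outside a central region is due to Diakonikolas et al. (2025). Lemma 1 shows how to generate such data, with exactly prescribed noise rates, without knowing the hidden direction.

### 3.3. The dichotomy

We call a model *LWE-hard* if both of the following hold:

- Under the standard assumption, no learner with accuracy $1/d$ runs in time polynomial in $d$.
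- Under the subexponential assumption, no such learner runs in time $2^{d^{a/6}}$.

The learner may know $\mathbf M$.

**Theorem 2.** *If $\mathbf M$ is singular and has distinct rows, the logistic model is LWE-hard.*

**Theorem 3.** *If $\mathbf M$ has distinct rows and one row is a convex combination of the others, the linear classifier model is LWE-hard. For $C=3$, every singular matrix with distinct rows has this property.*

Together with Theorem 1, these give the announced dichotomy. Under the standard assumption, and for matrices with distinct rows, polynomial-time learning is possible exactly when $\det\mathbf M\ne0$. This holds for the logistic model with any fixed $C$, and for linear classifiers with $C=3$. The rows are automatically distinct when $\Delta>0$, as in Section 1.1.

The dependence on $1/\sigma_0$ in Theorem 1 also cannot be made polylogarithmic. Replacing a singular $\mathbf M$ by $(1-2^{-n})\mathbf M+2^{-n}\mathbf I$ changes the law of each observation by at most $2^{-n}$, which does not affect our reduction. The determinant is a nonzero polynomial in the mixing weight, so the new matrix has smallest singular value at least $2^{-O(n)}$.

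## 4. Mixtures of two classifiers

Suppose that a binary label is supplied by one of two raters, and that the rater's identity is not recorded. If each rater uses a linear rule, then

$$
P(Y=1\mid\mathbf x)=\gamma F(\boldsymbol\beta_1'\mathbf x)+(1-\gamma)F(\boldsymbol\beta_2'\mathbf x),\tag{3}
$$

where $F(z)=I(z>0)$. Taking $F$ to be the logistic function gives a mixture of two logistic regressions.

Sun et al. (2014) and Chen et al. (2022) give algorithms for mixtures of linear classifiers under Gaussian covariates. In that setting, Diakonikolas et al. (2023) prove statistical query lower bounds that grow with the number of components. Under arbitrary covariates, two components already suffice for hardness.

**Theorem 4.** *For every fixed, known $\gamma\in(0,1)$ and either choice of $F$, model (3) is LWE-hard.*

The number two is optimal, since Theorem 1 covers a single component. If the rater's identity were recorded, the problem would split into two single-component problems and be solvable in polynomial time.

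## 5. Discussion

For linear classifiers, a singular misclassification matrix can leave enough information to classify accurately while making that information computationally inaccessible. The reliance of existing methods on invertibility is therefore unavoidable without further assumptions on the covariates or coefficients.

Our lower bounds are conditional on LWE and concern accuracy tending to zero. Under the subexponential assumption, padding the covariates further rules out polynomial time even at accuracy $1/\operatorname{polylog}(d)$, but we do not reach constant accuracy. In these respects the unconditional statistical query bounds of Diakonikolas et al. (2025) remain complementary. The margin in our instances is inverse polynomial, with an exponent depending on the learner, so we do not exclude algorithms whose running time is also polynomial in the inverse margin.

Two cases lie outside the dichotomy. The first is the linear classifier model with $C\ge4$ when $\mathbf M$ is singular but no row lies in the convex hull of the others. The second is a matrix with repeated rows. Merging two of three classes yields the noiseless intersection of two halfspaces, whose complexity is a long-standing open problem; see Alman et al. (2026) for recent progress.

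## Appendix A. Proofs

We first show that, in the absence of outliers, logistic probabilities with no linear trend are nearly constant. For a scalar function $u$, write $\|u\|=(Eu^2)^{1/2}$. Because of the intercept, constants count as linear functions of $\mathbf x$.

**Lemma 2.** *Let $\mathbf p$ follow the logistic model and put $\bar{\mathbf p}=E\mathbf p$. Suppose that every linear function $u$ satisfies*

$$
u^2\le K\|u\|^2\ \text{ almost surely},\qquad|\operatorname{cov}(p_i,u)|\le\delta\|u\|\ \text{ for all } i,
$$

*where $\delta\le1/(1024C^4K^3)$. Then $E\|\mathbf p-\bar{\mathbf p}\|_1\le(C^2+1)/K$.*

**Proof (Lemma 2).** Let $H=\{i:\bar p_i\ge1/(8CK)\}$ and $W=\sum_{i\notin H}p_i$, so that $EW\le1/(8K)$. Define

$$
u_{ij}=\log\frac{p_i\bar p_j}{p_j\bar p_i},\qquad D_{ij}=p_i\bar p_j-p_j\bar p_i=p_i\bar p_j(1-e^{-u_{ij}}).
$$

Each $u_{ij}$ is linear in $\mathbf x$. Let $\nu=\max_{i,j\in H}\|u_{ij}\|$, attained at the pair $(k,l)$. Since

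$$
E(D_{ij}u)=\bar p_j\operatorname{cov}(p_i,u)-\bar p_i\operatorname{cov}(p_j,u),
$$

we have

$$
\sum_{i,j\in H}E(D_{ij}u_{ij})\le C^2\delta\nu.\tag{4}
$$

On the other hand, pointwise,

$$
D_{ij}u_{ij}\ge\tfrac12\,p_i\bar p_j\,|u_{ij}|\min(|u_{ij}|,1)\ge0.\tag{5}
$$

Suppose $\nu>0$. The bound $u_{kl}^2\le K\nu^2$ gives $P(|u_{kl}|\ge\nu/2)\ge3/(4K)$, and Markov's inequality gives $P(W>1/2)\le1/(4K)$. Hence, with probability at least $1/(2K)$, we have both $|u_{kl}|\ge\nu/2$ and $p_i\ge1/(2C)$ for some $i\in H$. Since $u_{kl}=u_{il}-u_{ik}$, some $j\in\{k,l\}$ then has $|u_{ij}|\ge\nu/4$. By (4) and (5),

$$
\frac1{2K}\cdot\frac1{2C}\cdot\frac1{8CK}\cdot\frac\nu8\min(\nu/4,1)\le C^2\delta\nu.
$$

Thus $\min(\nu/4,1)\le1/(4K)$, and so $\nu\le1/K$.

Finally, $p_i-\bar p_i=\sum_jD_{ij}$. Pairs within $H$ satisfy $E|D_{ij}|\le E|u_{ij}|\le1/K$. The remaining pairs satisfy $E|D_{ij}|\le2\bar p_i\bar p_j$ and contribute at most $4EW\le1/K$ in total. ∎

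**Proof (Theorem 1).** It suffices to treat the logistic model. On the finite covariate space, a linear classifier is a limit of logistic models: perturb the intercepts to break ties, and then scale up the coefficients. The expected loss of the algorithm is continuous in the values $\mathbf p(\mathbf x)$.

Implied constants below depend only on $C$. We use that $K\ge\max(d^4,1/\sigma_0)$ and that $K$ exceeds a suitable constant.

*Uniform deviations.* One step of the algorithm is specified by a stratum index, the integer $N_S$, a matrix $\mathbf A$ with entries in $\{0,\ldots,N\}$, a covariate vector, a class and a sign. This takes $O(d^2\log N)$ bits. All rules $\mathbf h$ and test functions $\phi$ that can arise therefore belong to a fixed family of size $\exp\{O(\alpha^{-2}d^2\log N)\}$.

Since $N\alpha^2=\alpha^{-3}$, Hoeffding's inequality and a union bound show that the following hold throughout this family, with probability at least $1-1/K$:

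- the sample mean of $(y_j-q_j)\phi$ is at most $\alpha$ in absolute value, for every $j$;
- the sample and population means of $\|\mathbf h-\mathbf q\|^2$ differ by at most $\alpha$.

We work on this event.

*Termination.* At an update, the sample mean of $\pm(q_j-h_j)\phi$ exceeds $\alpha$. The sample mean of $\|\mathbf h-\mathbf q\|^2$ therefore falls by at least $2\alpha^2-\alpha^2=\alpha^2$, and truncation can only lower it further. Its initial value is at most 1, so the algorithm stops in step 3 within the allotted number of rounds. At that point the sample mean of $(q_j-h_j)\phi$ is at most $3\alpha$ in absolute value, for every $j$ and every current test function.

*Trimming removes few points.* Final strata with $N_S<N/(KL)$ hold at most a fraction $1/K$ of the sample. Fix any other final stratum $S$, and note that $N_S\ge K$.

At most $d$ deletions lower the rank of $\mathbf A$. Any other deletion multiplies the product of the nonzero eigenvalues by

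$$
1-\mathbf x_t'\mathbf A^+\mathbf x_t\le e^{-K/N_S}.
$$

This product is at most $(Nd)^d$. It is also a positive integer, being a coefficient of the characteristic polynomial up to sign. Summing over the at most $d$ possible nonzero ranks, the number of deletions is at most

$$
d+N_S\,d^2\log(Nd)/K\le N_SK^{-1/4}.
$$

In particular, $S^*$ contains at least $N/(2KL)$ sample points.

*The prediction is accurate on $S^*$.* In this step, $E$, $\operatorname{cov}$ and $\|u\|$ refer to the empirical distribution on the sample points in $S^*$. These include all points indexed by $R$. For a linear function $u(\mathbf x)=\mathbf b'\mathbf x$ and $\mathbf x\in S^*$,

$$
u(\mathbf x)^2\le(\mathbf b'\mathbf A\mathbf b)(\mathbf x'\mathbf A^+\mathbf x)\le K\|u\|^2,\tag{6}
$$

$$
u(\mathbf x)=\mathbf b'\mathbf A\mathbf A^+\mathbf x=\frac K{N_S}\sum_{t\in R}u(\mathbf x_t)\phi_t(\mathbf x).\tag{7}
$$

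The absolute values of the coefficients in (7) sum to at most $K\|u\|$.

Let $\theta_j=\rho\lfloor h_j/\rho\rfloor$, which is constant on $S$. The stopping rule gives

$$
|E(q_j-\theta_j)\phi_t|\le6\alpha KL+\rho=7\rho.
$$

By (7), every linear function $u$ therefore satisfies

$$
|E(q_j-\theta_j)u|\le7\rho K\|u\|.\tag{8}
$$

Applying (8) to $u-Eu$ gives $|\operatorname{cov}(q_j,u)|\le7\rho K\|u\|$. By (1), $\operatorname{cov}(\mathbf q,u)=\mathbf M'\operatorname{cov}(\mathbf p,u)$, so

$$
|\operatorname{cov}(p_i,u)|\le7\sqrt C\,\rho K\|u\|/\sigma_0\le7\sqrt C\,K^{-4}\|u\|.
$$

This and (6) verify the hypotheses of Lemma 2. Since $\mathbf M$ is stochastic,

$$
E\|\mathbf q-E\mathbf q\|_1\le E\|\mathbf p-E\mathbf p\|_1=O(1/K).
$$

Taking $u=1$ in (8) gives $|Eq_j-\theta_j|\le7\rho K$, and we have $|h_j-\theta_j|\le\rho$. It follows that

$$
E\|\mathbf h-\mathbf q\|^2\le E\|\mathbf h-\mathbf q\|_1=O(1/K).
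$$

*Conclusion.* Add the contributions of the small strata, the trimmed points, the uniform deviation and the failure event. The expected population loss is $O(K^{-1/4})$, which is at most $\epsilon$ when $\kappa$ is large. The algorithm performs polynomially many operations on rational numbers of polynomial length. ∎

**Proof (Lemma 1).** Under $H_0$, the vector $\mathbf v$ is uniform on the cube $\mathcal C=[-1/2,1/2)^{n+1}$, independently of $(c,\omega,Y)$. Since $c$ is independent of $Y$, so is $\mathbf w=c\mathbf v$. This proves the first claim.

Now assume $H_1$ and fix $\mathbf s\ne\mathbf 0$. We write $\mathbf s'\mathbf v=\sum_{k\ge1}s_kv_k$, and similarly for other vectors indexed from 0 to $n$. Note that $\|\mathbf s\|_1\le n^2$.

*Removing the LWE error.* Because $\mathbf s$ has integer entries, (2) gives

$$
v_0=\Big\langle\mathbf s'\mathbf v+\frac\eta c\Big(\omega+\frac{c\,\delta}\eta\Big)\Big\rangle,\qquad\delta=\frac{e+\zeta_0-\mathbf s'\boldsymbol\zeta}{Q},\qquad|\delta|\le\frac{2n^2}Q.
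$$

Condition on all the underlying draws except $U$. Then $\omega$ is uniform on an interval of length $1/4$, and the shift $c\delta/\eta$ is a constant of size at most $4n^2\eta$. Dropping this shift changes the law of $(\mathbf w,Y)$ by at most $16n^2\eta$.

We may therefore work with the ideal law in which $v_1,\ldots,v_n$ are independent uniform variables, independent of $(c,\omega,Y)$, and

$$
v_0=\langle\mathbf s'\mathbf v+\eta\omega/c\rangle=\mathbf s'\mathbf v+\eta\omega/c+J,\qquad J\in\mathbb Z.
$$

Under this law,

$$
w_0-\mathbf s'\mathbf w=\eta\omega+cJ.\tag{9}
$$

*The events $B_i$.* Rounding changes $(w_0-\mathbf s'\mathbf w)/\eta$ by at most $(n^2+1)2^{-\lfloor n/2\rfloor}\sqrt Q<1/8$. By (9), $B_i$ occurs if $J=0$ and $Z=i$, while $B_0$ occurs if $J\ne0$. This proves (a).

The density of $\mathbf s'\mathbf v$ is symmetric, log-concave and supported in $[-n^2/2,n^2/2]$. Hence $P(|\mathbf s'\mathbf v|\le1/4)\ge1/(2n^2)$. This event is independent of $Z$ and implies $J=0$, which proves (c).

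*The message is erased when $J\ne0$.* Fix $\omega$ and an integer $j\ne0$. On the event $J=j$, the map

$$
(v_1,\ldots,v_n,c)\mapsto(w_1,\ldots,w_n,\ w_0-\mathbf s'\mathbf w)
$$

is injective, with Jacobian $|j|c^n$ by (9). Replacing the last coordinate by $w_0$ preserves volume. Given $\omega$, the sub-probability density of $\mathbf w$ on this event is therefore

$$
f_{j,\omega}(\mathbf w)=\frac{I(1\le c\le2,\ \mathbf w/c\in\mathcal C)}{|j|\,c^n},\qquad\text{where }c=\frac{w_0-\mathbf s'\mathbf w-\eta\omega}{j}.
$$

Let $\tilde\omega$ be another possible message, and let $\tilde c$ be the value it gives at the same $(j,\mathbf w)$. Then $|\tilde c-c|\le\xi$, where $\xi=r\eta$. Call $(j,\mathbf w)$ *interior* if

$$
1+\xi\le c\le2-\xi\quad\text{and}\quad\|\mathbf w/c\|_\infty<(1-\xi)/2.
$$

At an interior point, $\tilde c\in[1,2]$ and $c(1-\xi)\le\tilde c\le c(1+\xi)$. Thus $\mathbf w/\tilde c\in\mathcal C$ and

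$$
f_{j,\tilde\omega}(\mathbf w)\ge(1+\xi)^{-n}f_{j,\omega}(\mathbf w)\ge(1-n\xi)f_{j,\omega}(\mathbf w).
$$

Each coordinate of $\mathbf v$ is uniform given $(c,\omega)$; for $v_0$ this uses $\mathbf s\ne\mathbf 0$. So the non-interior points have mass at most $2\xi+(n+1)\xi$ under the densities $f_{j,\omega}$, summed over all $j\ne0$. Writing $f_\omega=\sum_{j\ne0}f_{j,\omega}$, we obtain $\int(f_\omega-f_{\tilde\omega})_+\le(2n+3)\xi$. By symmetry,

$$
\|f_\omega-f_{\tilde\omega}\|_1\le2(2n+3)\xi.\tag{10}
$$

Define $P_{\mathbf s}$ from the ideal law by replacing $Y$ with an independent draw from $\mathbf g_0$ whenever $J\ne0$. This leaves (a) and (c) intact and makes (b) hold.

It remains to bound the effect of the replacement. Let $\tilde\omega$ now be an independent copy of $\omega$. On $J\ne0$, the joint density of $(\mathbf w,Y)$ at $(\mathbf w,y)$ is $E\{f_\omega(\mathbf w)I(Y=y)\}$ before the replacement and $E\{f_{\tilde\omega}(\mathbf w)I(Y=y)\}$ after it. By (10), the two laws are within $(2n+3)\xi$ in total variation. The total distance from the actual law is at most

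$$
16n^2\eta+(2n+3)r\eta=O(n^2Q^{-1/2}).\qquad∎
$$

The three lower bounds share the following step.

**Lemma 3.** *Suppose that, for all large $n$ and all $Q$ and $\mathbf s$ as in Lemma 1, a model contains a regression function $\mathbf q$ within $2^{-\Omega(n)}$ of $\mathbf g_i$ on $B_i$, for $0\le i\le r$. Then the model is LWE-hard.*

**Proof (Lemma 3).** Suppose a learner has accuracy $1/d=n^{-3}$ and time bound $T$, where $T$ is either a polynomial in $n$ or $2^{d^{a/6}}=2^{n^{a/2}}$. Let $Q$ be the smallest prime exceeding $T^2n^{10}$, so that $Q\le2T^2n^{10}$.

Convert $T+1$ LWE pairs into observations as in Section 3.2. Run the learner on the first $T$ and evaluate its rule on the last, using $\mathbf h=\mathbf 0$ if it fails to return a valid value in time. Compute

$$
V=\|\mathbf y-\mathbf g_0\|^2-\|\mathbf y-\mathbf h(\mathbf x)\|^2\in[-C,C],
$$

and declare $H_1$ with probability $1/2+V/(2C)$. For independent observations with regression function $\mathbf q$,

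$$
EV=E\|\mathbf q-\mathbf g_0\|^2-E\|\mathbf q-\mathbf h\|^2.
$$

Under $H_0$ we have $\mathbf q=\mathbf g_0$, so $EV\le0$.

Under $H_1$, the secret is nonzero except with probability $2^{-\Omega(n)}$. Given such a secret, Lemma 1 and the hypothesis show that the whole sample is within total variation distance

$$
(T+1)\{O(n^2Q^{-1/2})+2^{-\Omega(n)}\}=O(n^{-3})
$$

of a sample from the model with the covariate law of $P_{\mathbf s}$. By Lemma 1(c) and the accuracy of the learner,

$$
EV\ge\frac1{2n^2}\sum_{i=1}^r\pi_i\|\mathbf g_i-\mathbf g_0\|^2-O(n^{-3}).
$$

The sum is a positive constant because the $\mathbf g_i$ are not all equal. The test therefore has advantage $\Omega(n^{-2})$.

The conversion can be carried out to precision $2^{-3n}$. Given $c$, each coordinate of $\mathbf v$ has density at most $Q$, and there are $O(2^{n/2})$ rounding and wrap-around boundaries. Finite precision thus changes each observation with probability $2^{-\Omega(n)}$. The total running time is polynomial in $T$ and $n$, which contradicts the corresponding form of the assumption. ∎

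**Proof (Theorem 2).** Choose a rational $\boldsymbol\lambda\ne\mathbf 0$ with $\sum_i\lambda_i\mathbf M_{i*}=\mathbf 0$. Each row sums to one, so $\sum_i\lambda_i=0$. Scale $\boldsymbol\lambda$ so that its positive entries sum to one.

Since the rows are distinct, $\boldsymbol\lambda$ has at least three nonzero entries. After a change of sign and a relabelling, its positive entries are $\lambda_1,\ldots,\lambda_r$ with $r\ge2$. Take $\mathbf g_i=\mathbf M_{i*}$ and $\pi_i=\lambda_i$ for $i\le r$. Then

$$
\mathbf g_0=\sum_{j:\lambda_j<0}|\lambda_j|\,\mathbf M_{j*}.
$$

Define the linear predictors

$$
\boldsymbol\beta_i'\mathbf x=\begin{cases}-n(\tau-i)^2,&\lambda_i>0,\\-n/4+\log|\lambda_i|,&\lambda_i<0,\\-n,&\lambda_i=0.\end{cases}\tag{11}
$$

On $B_i$ with $i\ge1$, class $i$ has predictor at least $-n/16$ and every other class has predictor at most $-n/4$. Hence $\mathbf q=\mathbf g_i+O(e^{-3n/16})$.

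On $B_0$, every class with $\lambda_i\ge0$ has predictor at most $-n$. The classes with $\lambda_j<0$ then have probabilities $|\lambda_j|+O(e^{-3n/4})$, so $\mathbf q=\mathbf g_0+O(e^{-3n/4})$. Lemma 3 applies. ∎

**Proof (Theorem 3).** If row $k$ is a convex combination of the others, we may choose $\boldsymbol\lambda$ with the single negative entry $\lambda_k=-1$. It has at least two positive entries because the rows are distinct. The largest predictor in (11) belongs to class $i$ on $B_i$ for $i\ge1$, and to class $k$ on $B_0$. Since $\mathbf M_{k*}=\mathbf g_0$, this linear classifier satisfies the hypothesis of Lemma 3 exactly.

When $C=3$, a linear dependence among three distinct stochastic rows has three nonzero coefficients summing to zero. One coefficient differs in sign from the other two, and its row is a convex combination of theirs. ∎

**Proof (Theorem 4).** Take $r=2$ and $(\pi_1,\pi_2)=(\gamma,1-\gamma)$. Let $\mathbf g_1$ and $\mathbf g_2$ give the event $Y=1$ probability one and zero respectively, so that $\mathbf g_0$ gives it probability $\gamma$. Set

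$$
\boldsymbol\beta_1'\mathbf x=n\{(\tau-2)^2-1/4\},\qquad\boldsymbol\beta_2'\mathbf x=n\{1/4-(\tau-1)^2\}.
$$

The signs of these predictors are $(+,+)$ on $B_1$, $(-,-)$ on $B_2$ and $(+,-)$ on $B_0$. On each of these events, both have absolute value at least $3n/16$. So (3) equals $1$, $0$ and $\gamma$ respectively, exactly for the threshold link and within $2^{-\Omega(n)}$ for the logistic link. Lemma 3 completes the proof. ∎
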